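\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\zl}{{\mathbb Z_l}}
\newcommand{\ql}{{\mathbb Q_l}}
\newcommand{\Fl}{\overline{\mathbb F}_l}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\ph}{\varphi}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fE}{\mathfrak E}
\newcommand{\fG}{\mathfrak G}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\fW}{\mathfrak W}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fn}{\mathfrak n}
\newcommand{\tY}{\tilde Y}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\Det}{\operatorname{Det}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ver}{\operatorname{ver}}
\newcommand{\tr}{\operatorname{tr}}
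\newcommand{\pr}{\operatorname{pr}}
\newcommand{\qed}{\hfill$\Box$}
\newcommand{\proof}{{\sc Proof.}\ \ }
\newcommand{\Section}[2]{\par\bigskip\bigskip{\large #1\,.\ \ {\sc #2}}\par\nopagebreak}
\newenvironment{stmt}[1]{\begin{description}\item[{\normalfont\scshape #1.}]\itshape}{\end{description}}

\begin{document}
\title{Tame derivatives and the `main conjecture' of\\ equivariant Iwasawa theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

The setting of this paper consists of
\begin{enumerate}
\item[] an odd prime $l$ and a Galois extension $K/k$ of totally real fields, with $k$ a number field and $K$ finite over the cyclotomic $\zl$-extension $k_\infty$ of $k$ (put $G=G(K/k)$, $\Ga_k=G(k_\infty/k)$),
\item[] a finite set $S$ of primes of $k$ which includes the archimedean primes and those ramified in $K$, and the Galois group $X$ of the maximal abelian $S$-ramified $l$-extension of $K$.
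\end{enumerate}
Write $\La G=\zl[[G]]$ and let $\cQ G$ be its total ring of fractions. Ritter and Weiss [RW2] attach to these data a class $\mho\in K_0T(\La G)$ refining $X$ and an Iwasawa $L$-function $L_{K/k}$. With the maps
$$K_0T(\La G)\stackrel{\partial}{\longleftarrow}K_1(\cQ G)\stackrel{\Det}{\longrightarrow}\Hom^*(R_lG,(\cQ^{\rm c}\Ga_k)^\times)\,,$$
their `main conjecture' predicts a unique $\Theta\in K_1(\cQ G)$ such that $\Det\Theta=L_{K/k}$ and $\partial\Theta=\mho$. They prove the existence of $\Theta$ when Iwasawa's invariant $\mu_{K/k}$ is zero [RW10], as does Kakde [Ka]. Johnston and Nickel [JN] prove it without this hypothesis when $G$ has an abelian Sylow $l$-subgroup.

A class in a Grothendieck group retains little of a module. We show that the $l$-adic $L$-functions give $X$ itself, and we assume nothing about $\mu_{K/k}$. While $L_{K/k}$ is the determinant of a presentation matrix, its derivatives in tamely ramified directions are coefficients of the inverse matrix.

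We first describe the algebraic side. Fix $\ga\in G(\bar k/k)$ whose image in $G$ generates a central open subgroup $\Ga\simeq\zl$. Let $\fG=G(k_S/k)$, with $k_S$ the maximal $S$-ramified extension, and let $d:\fG\to Y$ be the universal continuous cocycle into a $\La G$-module. Then $\tY=Y/\La G\,d\ga$ contains $X$, and $\mho=[\tY]-[\La G/(\ga-1)]$ by definition. This module has square presentation matrices $A$, so $\tY=\La G^s/\La G^sA$ (see \S1).

Put $\Omega=K(\mu_l)$ and $\fA=G(\bar k/\Omega)$. Let $H$ be the largest unramified abelian $l$-extension of $\Omega$ in which the primes above $S$ split completely and on whose group $G(\Omega/K)$ acts by the Teichm\"uller character. Regard $Z=G(H/\Omega)(-1)$ as a right $\La G$-module. After fixing a generator $(\zeta_{l^n})$ of $\zl(1)$, restriction gives surjections
$$v:\fA\to X\,,\qquad w:\fA\to Z\,.$$
For $\si\in\fA$ set $\si^\pm=\si\cdot(\iota\si\iota)^{\pm1}$, where $\iota$ is a fixed complex conjugation.

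Next comes the analytic side. For a prime $\fQ$ of $\bar k$ outside $S$, let $\ph_\fQ\in G(\bar k/k)$ be an arithmetic Frobenius element. Let $\tau_\fQ$ be an element of the inertia group which multiplies the $l^n$-th roots of a uniformizer of $k$ by $\zeta_{l^n}$, for all $n$. Take an \emph{abelian} group $U$ with $\Ga\le U\le G$ and put $F=K^U$. Write $\la_{U,S}\in\cQ U$ for the pseudomeasure of $K/F$ [Se], and $\nu_{U,S}=(\ga-1)\lambda_{U,S}\in\La U$.

Call $(m,S_1)$ \emph{admissible} if $S_1\supseteq S$ is finite and the $S_1$-class group of $F(\mu_{l^m})$ is trivial. Suppose that $\fQ$ lies outside $S_1$ and that $\ph_\fQ$ fixes $F(\mu_{l^m})$, and let $\fq$ be the prime of $F$ below $\fQ$. Then there is a character $\psi:G(\bar k/F)\to\Z/l^m$, unramified outside $S_1\cup\{\fq\}$, with $\psi(\tau_\fQ)=1$. One example is the corestriction of the Kummer character of an $S_1$-generator of the prime of $F(\mu_{l^m})$ below $\fQ$. With $\lambda$ the pseudomeasure of $F$ for the set $S_1\cup\{\fq\}$, and $\bar g$ the image of $g$ in $U$, put
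$$D_\fQ=\int\psi(g)\,\bar g\ d\big((\ga-1)\lambda\big)(g)\ \in\ \La U/l^m\,.$$
This is a first Kolyvagin derivative, made of partial zeta values and power residue symbols. We call $\delta_U\in\nu_{U,S}^{-1}\La U/\La U$ the \emph{tame logarithmic derivative} of $\lambda_{U,S}$ at $\si\in\fA$ if
$$D_\fQ\longrightarrow\nu_{U,S_1}\,\delta_U\quad\text{in}\quad\La U/(l^m,\nu_{U,S_1})\quad\text{as}\quad\ph_\fQ\to\si\,,$$
for all admissible $(m,S_1)$ and all choices of $\psi$. There is at most one such $\delta_U$ (Lemma {\sc b}). Finally, $\pr_U:\cQ G\to\cQ U$ is the projection along the cosets $gU\ne U$.

\begin{stmt}{Theorem} The following statements hold for every $K/k$ and $S$.
\begin{enumerate}
\item There is a unique function $\delta:\fA\to\cQ G/\La G$ such that $\pr_U\delta(\si)$ is the tame logarithmic derivative of $\lambda_{U,S}$ at $\si$, for all $\si$ and all abelian $U\ge\Ga$. It has the form
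$$\delta(\si)=\langle v(\si),w(\si)\rangle$$
for a $\La G$-bilinear pairing $X\times Z\to\cQ G/\La G$. The right kernel of the pairing is $0$. Its left kernel is $X_0\simeq\bigoplus_\fp\ind_{G_\fp}^G\zl(1)$, summed over the finite $\fp\in S$ at which the completions of $K$ contain $\mu_l$.
\item The functions $\rho\mapsto\delta(\si^+\rho^-)$ on $\fA$, for $\si\in\fA$, form a $\La G$-module isomorphic to $X/X_0$. Its annihilator is $\{a\in\La G:a\delta=0\}$. The whole $\La G$-module $X$ is determined, up to isomorphism, by $\delta$ and the decomposition groups at $S$.
\item The matrix $A$ can be chosen so that $\Theta=[A]\,[\ga-1]^{-1}$ has $\Det\Theta=L_{K/k}$ and $\partial\Theta=\mho$. The pairing in {\rm 1.} is $\langle v,w\rangle=vA^{-1}w$, with $v$ written as a row and $w$ as a column.
\end{enumerate}
\end{stmt}

The emphasis is on parts 1 and 2. Part 3 shows that they extend the theorem of [RW10], without its hypothesis. In finite terms, if the $v(\si_i)$ generate $X$ and the $w(\si_i)$ generate $Z$, then the rows of the matrix $(\delta(\si_i^+\si_j^-))$ span a copy of $X/X_0$ and its columns span a copy of $Z$.

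Two limitations should be stated. The function $\delta$ does not depend on $S$, whereas $X_0$ grows with $S$, so $\delta$ alone does not see $X_0$. Also, we do not prove the uniqueness of $\Theta$, which amounts to $SK_1(\cQ G)=0$; see [RWu].

The use of derivatives at auxiliary primes to go beyond the main conjecture is due to Kolyvagin and Rubin [Ru]. Kurihara [Ku] obtains from them all higher Fitting ideals of the components of Iwasawa modules at characters of order prime to $l$, under further hypotheses; see also [Sa] and [An]. These results concern commutative rings, and Fitting ideals do not distinguish a presentation matrix from its transpose. That such a derivative should be a regulator is an idea of Gross [Gr]. Part 1 also resembles the recovery of the linking form of a 3-manifold from its torsion [Tu].

We rely on the three results below. Recall that $G$ is \emph{$l$-elementary} if it is the direct product of a cyclic group of order prime to $l$ and a pro-$l$ group, and that $\La_\wedge G$ is the $l$-adic completion of the localization of $\La G$ at $\La\Ga\setminus l\La\Ga$. For open $V\le G$, let $\lambda_V$ be the pseudomeasure of $K^{[V,V]}/K^V$. For a square matrix $x$, let $x_V$ be its determinant after restriction to $V$ and deflation to $V^\ab$. We write $\mu(\cdot)$ for the M\"obius function of subgroup lattices and $\ver$ for the transfer.

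\begin{enumerate}
\item[(I)] [JN, Theorem 1.1], which builds on [DK]. For abelian $G$ the `main conjecture' is true. That is, $(\ga-1)\lambda_G$ is $\det A$ times a unit of $\La G$.
\item[(II)] [JN, \S12]. A central unit of $\cQ G$ is a reduced norm from $K_1(\La G)$ if this is so for its images under restriction and deflation to all one-dimensional $l$-elementary subquotients of $G$.
\item[(III)] [RW10, Propositions 5 and 6], the second of which builds on [DR]. Let $G$ be $l$-elementary and $U$ an abelian normal open subgroup of $l$-power index. Then
$$\sum_{U\le V\le G}\mu(V/U)\ver_V^U(z_V)\in\tr_{G/U}(\La_\wedge U)$$
for $z_V=\lambda_V$, and for $z_V=x_V$ with $x$ any invertible matrix over $\La_\wedge G$.
\end{enumerate}
None of them involves $\mu_{K/k}$.

The proof of the {\sc Theorem} is organized around four propositions. The first says how $A$ changes when new primes are allowed to ramify. Let $\fQ_1,\dots,\fQ_r$ lie over distinct primes $\fq_i\notin S$ of $k$, with norms $q_i\equiv1\bmod l$, and write $\ph_i,\tau_i$ for $\ph_{\fQ_i},\tau_{\fQ_i}$. Put $S'=S\cup\{\fq_1,\dots,\fq_r\}$. Let $K'$ be the composite of $K$ with a finite abelian $S'$-ramified $l$-extension of $k$, and $G'=G(K'/k)$.

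\begin{stmt}{Proposition 1} The module $\tY$ of $(K'/k,S')$ has a presentation matrix $A'$ of size $s+r$ whose first $s$ rows deflate to $(A\mid-w_{\fQ_1},\dots,-w_{\fQ_r})$ over $\La G$, and whose row $s+i$ is
$$q_i^{-1}(\tau_i^{q_i}-1)\,(\hat v_i\mid *)+q_i^{-1}(1+\tau_i+\dots+\tau_i^{q_i-1}-\ph_i)\,e_{s+i}\,.$$
Here $e_{s+i}$ is the unit row and $\hat v_i$ deflates to a row representing $d\ph_i\in\tY$. The column $w_{\fQ_i}$ represents the class of the extension $(1.1)$ attached to $\fQ_i$.
\end{stmt}

A column $w$ defines an element $v\mapsto vA^{-1}w$ of $X^*=\Hom_{\La G}(X,\cQ G/\La G)$. The columns $w_\fQ$ are governed by Frobenius elements.

\begin{stmt}{Proposition 2} There is an exact sequence $0\to Z\to X^*\to B\to0$, with $B$ free of finite rank over $\zl$ and $B^*\simeq\bigoplus_\fp\ind_{G_\fp}^G\zl(1)$, such that $w_\fQ\to w(\si)$ in $X^*$ as $\ph_\fQ\to\si\in\fA$.
\end{stmt}

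Both are proved in \S1, and in \S2 we derive parts 1 and 2 of the {\sc Theorem} from them.

They also yield a substitute for $\mu_{K/k}=0$: the determinant becomes non-zero modulo $l$ once tame variables are added. Such variables occur in the Taylor--Wiles method and in horizontal Iwasawa theory [KN, Km], and auxiliary primes are used to avoid $\mu$-invariants in [BBDS]. For $\Sigma=(\Z/l^n)^r$ we identify $\zl[[\Ga_k\times\Sigma]]$ with a quotient of $\zl[[T_0,\dots,T_r]]$, the generators of the factors corresponding to the $1+T_i$. Given a character $\beta:G\to\Fl^\times$, let $\theta:\La(G\times\Sigma)\to\Fl[[\Ga_k\times\Sigma]]$ be induced by $\beta$ times the natural map of groups.

\begin{stmt}{Proposition 3} Given $\beta$, there are $r$ and $c$ with the following property. For every $n\ge1$, the data of Proposition {\rm1} can be chosen so that $G'=G\times(\Z/l^n)^r$ and $\det\theta(A')$ contains a monomial of degree $\le c$ in $T_0,\dots,T_r$.
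\end{stmt}

This is shown in \S3. The last proposition recognizes determinants by congruences. Let $\bar G=C\times P$ be a finite quotient of an $l$-elementary $G$, with $P$ its Sylow $l$-subgroup. A \emph{test pair} is a pair $C\le U\lhd V\le\bar G$ such that $U$ is central in $V$ or has index $l$ in $V$. Let $\fE(U,V)$ be the ring of families $(a_{V'})_{U\le V'\le V}$ in $\zl[U^\ab]^V$ which are constant on $V$-conjugacy classes of subgroups. Let $\fW(U,V)$ consist of the families which satisfy
$$\sum_{V'\le V''\le N_V(V')}\mu(V''/V')\,a_{V''}\in\tr_{N_V(V')/V'}(\zl[U^\ab])\quad\text{for all }V'\,.$$

\begin{stmt}{Proposition 4} Let $f$ be a homomorphism from $R_l\bar G$ to the units of $\Z_l^{\rm c}$. Assume that for each $V\ge C$ there is a unit $f_V\in\zl[V^\ab]$ with $\chi(f_V)=f(\ind_V^{\bar G}\chi)$ for all linear $\chi$. If $(\ver_{V'}^Uf_{V'})_{V'}\in\fW(U,V)$ for every test pair, then $f=\Det y$ with $y\in\zl[\bar G]^\times$.
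\end{stmt}

Its proof, in \S4, takes the place of the induction in [RW10, \S\S4,5]. It uses the integral logarithm of Oliver and Taylor and, like [Ka], the centralizers of cyclic subgroups. Part 3 of the {\sc Theorem} follows in \S5.

\Section{1}{Proof of Propositions 1 and 2}

With $\Delta$ denoting augmentation ideals, $Y=\La G\otimes_{\La\fG}\Delta\fG$ and $d\si=1\otimes(\si-1)$. There is an exact sequence $0\to X\to Y\to\Delta G\to0$ in which $v(\si)\mapsto d\si$. Over $\La\Ga$, the module $X$ is torsion and $\Delta G$ is free. Hence $\La G\,d\ga$ is free and meets $X$ trivially. The quotient $\tY/X=\Delta G/(\ga-1)\La G$ is $\zl$-free and killed by $\ga-1$.

For a finitely generated torsion module $N$ with no non-zero finite submodule, put
$$N^*=\Hom_{\La G}(N,\cQ G/\La G)=\Ext^1_{\La G}(N,\La G)\,.$$
The projection $\pr_U$ identifies $N^*$ with the module formed in the same way over $\La U$. The case $U=\Ga$ shows that $*$ is an exact duality between such left and right modules.

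\begin{stmt}{Lemma a} $Y$ has projective dimension $\le1$, and $X^*=\Ext^1_{\La G}(Y,\La G)=H^2(\fG,\La G)$. The relations among any $s$ generators of $\tY$ form a free module of rank $s$.
\end{stmt}

\proof We have ${\rm cd}_l\,\fG\le2$, and the weak Leopoldt conjecture holds for $K$ [NSW, 10.3.25]. So $H_j(G(k_S/K),\Delta\fG)=H_{j+1}(G(k_S/K),\zl)=0$ for $j\ge1$. This gives $\Ext^i_{\La G}(Y,N)=H^{i+1}(\fG,N)$ for finite $N$ and $i\ge1$. The first sentence follows, since $\Ext^i_{\La G}(\Delta G,\La G)=0$ for $i\ge1$.

Let $N$ be simple. Complex conjugations act trivially on $N$, so its global Euler characteristic vanishes [NSW, 8.7.4]. As $\Hom(Y,N)$ is the group of 1-cocycles, this says
$$\dim\Hom(Y,N)-\dim\Ext^1(Y,N)=\dim N\,.$$
Therefore $\Hom(\tY,N)$ and $\Ext^1(\tY,N)$ have equal dimension. The relation module is thus projective with the same simple quotients, counted with multiplicity, as $\La G^s$. Hence it is free. \qed

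In particular $X$ and $\tY$ have no non-zero finite submodules, and $\tY^*=\La G^s/A\La G^s$ maps onto $X^*$ with kernel $(\tY/X)^*$.

We turn to Proposition 1. By [NSW, 11.3.5], the kernel of $X_{S'}\to X_S$ is the direct sum of the modules $\La G/\La G(\ph_i-q_i)$, generated by the $d\tau_i$. The same then holds for $\tY_{S'}\to\tY_S$. For a single prime this reads
$$0\to\La G/\La G(\ph_\fQ-q)\to\tY_{S\cup\{\fq\}}\to\tY_S\to0\,.\leqno(1.1)$$
So $\tY_{S'}$ is generated by lifts of the given generators of $\tY_S$ and by the $d\tau_i$. Its relations are generated by the rows $(A\mid-w_{\fQ_1},\dots,-w_{\fQ_r})$ and $(1-\ph_i/q_i)e_{s+i}$.

Now $\tY_{S'}$ is the deflation to $G$ of the module of $(K'/k,S')$, and the kernel of $\La G'\to\La G$ lies in the radical. Thus the generators lift to generators over $\La G'$, and the first $s$ rows lift to relations. Applying $d$ to the tame relation $\ph_i\tau_i=\tau_i^{q_i}\ph_i$ gives
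$$(\tau_i^{q_i}-1)\,d\ph_i+(1+\tau_i+\dots+\tau_i^{q_i-1}-\ph_i)\,d\tau_i=0\,,$$
which is $q_i$ times the asserted row $s+i$. Hence all rows of $A'$ are relations. By Lemma {\sc a}, $A'=bA''$ with $A''$ a presentation matrix and $b$ square. Both $A'$ and $A''$ deflate to presentation matrices, so $b$ is invertible modulo the radical, and therefore invertible. \qed

For Proposition 2, let $K_n$ be the fixed field of $\Ga^{l^n}$. Put $\Omega_n=K_n(\mu_l)$, which contains $\mu_{l^n}$, and $\La_n=\Z/l^n[G(K_n/k)]$. By Shapiro's lemma, and since $[\Omega:K]$ is prime to $l$,
$$X^*\otimes_{\La G}\La_n=H^2(\fG,\La_n)=H^2(G(k_S/\Omega_n),\mu_{l^n})(-1)_{G(\Omega/K)}\,.$$
Kummer theory [NSW, 8.3.11] gives the exact sequence
$$0\to{\rm Cl}_S(\Omega_n)/l^n\to H^2(G(k_S/\Omega_n),\mu_{l^n})\to\textstyle\bigoplus\Z/l^n\to\Z/l^n\to0\,,$$
the sum being over the finite primes of $\Omega_n$ above $S$. Twist by $-1$ and take $G(\Omega/K)$-coinvariants, which kills the last term. In the limit we obtain $0\to Z\to X^*\to B\to0$ with $B=\bigoplus H^2(k_\fp,\La G)$, summed over the finite $\fp\in S$. By local duality, $B$ is the Pontryagin dual of the sum of the groups of $l$-power roots of unity in the completions of $K$ above $S$. Each of these groups is trivial or $\mu_{l^\infty}$, which gives the assertions on $B$.

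Suppose that $\ph_\fQ$ fixes $\Omega_n$. Then $w_\fQ$ has the same image in $H^2(\fG,\La_n)$ as the pushout of (1.1) along $d\tau_\fQ\mapsto1\in\La_n$. Up to sign, this is the transgression of the equivariant homomorphism
$$G(k_{S\cup\{\fq\}}/k_S)\to\La_n\,,\qquad\tau_\fQ\mapsto1\,,\leqno(1.2)$$
because transgression is the pushout of the class of the group extension [NSW, 2.4.4]. Under the identification above, (1.2) corresponds to the local Kummer class of a uniformizer at the prime of $\Omega_n$ below $\fQ$. Its transgression, the boundary map of the localization sequence, is up to sign the class of that prime in ${\rm Cl}_S(\Omega_n)/l^n$. These signs are universal, and we normalize $Z\to X^*$ so that their product is $+1$. By Artin reciprocity, $w_\fQ$ and $w(\si)$ now agree in $H^2(\fG,\La_n)$ once $\ph_\fQ$ is close to $\si$. \qed

{\sc Remark A.} Let $\langle\ ,\ \rangle$ be the evaluation pairing on $X\times Z\subseteq X\times X^*$. The embedding of $Z$ was defined over the fields $K_n$, so the pairing of $K/K^U$ is $\pr_U\langle\ ,\ \rangle$. For $S_1\supseteq S$, the map $X_{S_1}\to X_S$ is dual to inflation on $H^2$, which respects the classes of primes. Hence $\langle v(\si),w(\si)\rangle$ is independent of $S$.

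\Section{2}{Deriving parts 1 and 2 of the Theorem}

Removing the Euler factor at a prime $\fq\notin S$ of norm $q$ has the effect
$$L_{K/k,S\cup\{\fq\}}=\Det(1-\ph_\fQ/q)\,L_{K/k,S}\,,\leqno(2.1)$$
and likewise for pseudomeasures. The factor $1-\ph_\fQ/q$ is a non-zero-divisor modulo every $l^m$, since $\ph_\fQ$ has infinite order in $\Ga_k$.

\begin{stmt}{Lemma b} There is at most one tame logarithmic derivative of $\lambda_{U,S}$ at $\si$.
\end{stmt}

\proof Write the difference of two of them as $y/\nu_{U,S}$ with $y\in\La U$. Given $m$, choose an admissible $(m,S_1)$. Then $\nu_{U,S_1}=E\nu_{U,S}$, with $E$ a product of Euler factors. By Chebotarev's theorem $\si$ is a limit of Frobenius elements, so $Ey\in(l^m,E\nu_{U,S})$. Hence $y\in(l^m,\nu_{U,S})$. As this holds for all $m$, we get $y\in(\nu_{U,S})$. \qed

Every coset $g\Ga$ lies in the abelian group $\langle g\rangle\Ga$, so $\delta$ is unique. Define $\delta(\si)=\langle v(\si),w(\si)\rangle$. We must show that $\pr_U\delta(\si)$ is the tame logarithmic derivative. It is killed by $\nu_{U,S}$, since $\nu_{U,S}$ annihilates $X$ by (I). By Remark A we may replace $(k,G,S)$ by $(F,U,S_1)$. Write $\nu=\nu_{U,S_1}$.

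Apply Proposition 1 with $r=1$ and with $K'$ the composite of $K$ and the field cut out by $\psi$. By (I), the image of $(\ga-1)\lambda$ in $\La G'$ is $u'\det A'$ for a unit $u'$. Deflating to $U$ and cancelling $E=1-\ph_\fQ/q$ gives $\nu=u\det A$, where $u$ is the image of $u'$.

Consider the ring homomorphism
$$\La G'\to(\La U/l^m)[\varepsilon]/(\varepsilon^2)\,,\qquad g\mapsto\bar g\,(1+\psi(g)\varepsilon)\,.$$
It takes $(\ga-1)\lambda$ to $\nu E+\varepsilon D_\fQ$. As $q\equiv1\bmod l^m$ and $\psi(\tau_\fQ)=1$, it takes $A'$ to a matrix
$$\begin{pmatrix}A+\varepsilon*&-w_\fQ+\varepsilon*\\ \varepsilon\,v_\fQ&E+\varepsilon*\end{pmatrix},$$
where the row $v_\fQ$ represents $d\ph_\fQ$. Modulo $(E,\det A)$, the determinant of this matrix is $\varepsilon\,v_\fQ\,{\rm adj}(A)\,w_\fQ$. Therefore
$$D_\fQ\equiv\nu\cdot v_\fQA^{-1}w_\fQ\mod(l^m,\nu,E)\,.\leqno(2.2)$$

Let $\ph_\fQ\to\si$. Then $E\to0$ and $v_\fQ\to v(\si)$ in $\tY$. By Proposition 2, every accumulation point of the $w_\fQ$ in the compact group $\tY^*$ restricts to $w(\si)\in X^*$. The map $\tY\times\tY^*\to\La U/\nu$ given by $(y,w)\mapsto\nu\cdot yA^{-1}w$ is continuous. So (2.2) shows that $D_\fQ\to\nu\,\langle v(\si),w(\si)\rangle$, as required.

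The right kernel of the pairing is zero because $Z\subseteq X^*$. Dualizing Proposition 2 gives $0\to B^*\to X\to Z^*\to0$, so the left kernel is $X_0=B^*$. This proves part 1.

Complex conjugation acts as $+1$ on $X$ and as $-1$ on $G(H/\Omega)$. Hence $v(\si^+\rho^-)=2v(\si)$ and $w(\si^+\rho^-)=2w(\rho)$, and
$$\delta(\si^+\rho^-)=4\,\langle v(\si),w(\rho)\rangle\,.\leqno(2.3)$$
The $\La G$-linear map $x\mapsto4\langle x,w(\cdot)\rangle$ thus has kernel $X_0$, and its image is the set of functions named in part 2. By (2.3), the values of $\delta$ are exactly the values of the pairing. This gives the annihilator.

Again by (2.3), $G(\bar k/H)$ is the set of $\rho$ with $\delta(\si^+\rho^-)=0$ for all $\si$. So $\delta$ determines $H$. Put $\La_n'=\Hom(\La_n,\mu_{l^n})$. By Poitou--Tate duality [Mi, II.3], $H^2(\fG,\La_n)$ is dual to the compactly supported cohomology group $H^1_c(\fG,\La_n')$. This is the group of pairs $(z,(m_\fp)_\fp)$, with $\fp$ running over the finite primes in $S$, where $z$ is a 1-cocycle whose restriction to the decomposition group at $\fp$ is the coboundary of $m_\fp\in\La'_n$. The pairs coming from a single element of $\La_n'$ are factored out.

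On $G(k_S/\Omega)$, such a $z$ is an equivariant homomorphism that kills all decomposition groups above $S$. It therefore vanishes on $G(k_S/H)$, and $z$ is inflated from $G(H/k)$. Thus $X^*=\varprojlim H^2(\fG,\La_n)$ is computed from the group $G(H/k)$, its map to $G(\Omega/k)$ and its decomposition subgroups at $S$. The same is then true of $X=X^{**}$, and part 2 is proved. \qed

\Section{3}{Proof of Proposition 3}

Let $\theta_0:\La G\to\Fl[[T_0]]$ be $\theta$ for $r=0$, and let $r$ be the corank of $\theta_0(A)$ over the field $\mathbb K=\Fl((T_0))$. The two cokernels $\mathbb K\otimes\tY$ and $\tY^*\otimes\mathbb K$ have dimension $r$. The modules $\tY/X$, $(\tY/X)^*$ and $B$ are finitely generated over $\zl$, so they vanish on tensoring with $\mathbb K$. Moreover $\theta_0(\ga-1)\ne0$. Hence the first cokernel is spanned by $X$, and the second equals $X^*\otimes\mathbb K$ and is spanned by $Z(\ga-1)$.

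As in \S2, the map $(v,w):\fA\to X\times Z$ is onto. So we can choose $\si_1,\dots,\si_r\in\fA$, with $w(\si_i)\in Z(\ga-1)$, such that the $v(\si_i)$ and the $w(\si_i)$ give bases of the two cokernels.

For $r$ rows $\mathbf v$ and $r$ columns $\mathbf w$, put
$$b(\mathbf v,\mathbf w)=\det\theta_0\begin{pmatrix}A&-\mathbf w\\ \mathbf v&0\end{pmatrix}.$$
This determinant is unchanged if the zero block is replaced by any other block. Indeed, in the cofactor of an entry of that block, the first $s$ rows have rank at most $(s-r)+(r-1)<s$. By row and column operations, $b$ therefore depends only on the images of $\mathbf v$ and $\mathbf w$ in the two cokernels, and it is non-zero when these are bases. Thus $b$ is a continuous function on $\tY^r\times(X^*)^r$. Its value at $((v(\si_i)),(w(\si_i)))$ has some finite order $c_0$ in $T_0$. Put $c=c_0+r$.

Given $n$, choose the $\fQ_i$ with $\ph_i$ so close to $\si_i$ that
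\begin{enumerate}
\item[] $\ph_i$ fixes $\Omega_n$, and $\theta_0(\ph_i)\equiv1\bmod T_0^{c_0+1}$,
\item[] $w_{\fQ_i}$ and $w(\si_i)$ agree in $H^2(\fG,\La_n)$,
\item[] $b(\mathbf v,\mathbf w)$ has order $c_0$ for $\mathbf v=(d\ph_i)$ and $\mathbf w=(w_{\fQ_i})$.
\end{enumerate}
This is possible by Chebotarev's theorem and Proposition 2. As $w(\si_i)$ is a multiple of $\ga-1$, it maps to zero in $H^2(\fG,\Z/l^n)$. So the composite of (1.2) with the augmentation $\La_n\to\Z/l^n$ has trivial transgression. It therefore extends to a character $\psi_i$ of $G(\bar k/k)$, unramified outside $S\cup\{\fq_i\}$, with $\psi_i(\tau_i)=1$. Adjoining the fields of the $\psi_i$ to $K$ gives $K'$ with $G'=G\times(\Z/l^n)^r$ and $\theta(\tau_i)=1+T_i$.

Let $\mathfrak t=(T_1,\dots,T_r)$ and work modulo $T_0^{c_0+1}$. Since $q_i\equiv1\bmod l^n$, the last $r$ rows of $\theta(A')$ have entries in $\mathfrak t$. Modulo $\mathfrak t^2$, row $s+i$ is $T_i\theta_0(d\ph_i)$ followed by $r$ linear forms in $T_1,\dots,T_r$. These forms do not affect the determinant, as we saw above. Hence
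$$\det\theta(A')\equiv T_1\cdots T_r\;b(\mathbf v,\mathbf w)\mod(\mathfrak t^{r+1},T_0^{c_0+1})\,,$$
and the monomial $T_0^{c_0}T_1\cdots T_r$ occurs. \qed

\Section{4}{Proof of Proposition 4}

\begin{stmt}{Lemma c} $\fW(U,V)$ is a subring of finite index in $\fE(U,V)$. If $U$ is central in $V$, then $\fW(U,V)=\fB\otimes\zl[U]$, where $\fB$ is the Burnside ring of $V/U$, embedded by counting fixed points.
\end{stmt}

\proof For $[V:U]=l$, the only condition is that $a_U-a_V$ lie in the trace ideal, and the claim is clear. The central case is the known description of $\fB$ by congruences [KT], whose proof we recall. For the fixed point numbers of a $V/U$-set, the sum at $V'$ counts the points with stabilizer $V'$, because $V/U$ is an $l$-group. The group $N_V(V')/V'$ permutes these points freely, so the congruences hold. Conversely, let $a$ satisfy the congruences and let $V'$ be maximal with $a_{V'}\ne0$. Then $a_{V'}$ is divisible by $[N_V(V'):V']$. Subtract the corresponding multiple of the set $V/V'$ and continue. \qed

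Put $O=\zl[C]$. This is a product of unramified rings, with Frobenius ${\rm Fr}$ induced by the $l$-th power map on $C$. Every irreducible character of $\bar G$ is induced from a linear character of some $V\ge C$, so $f$ is Galois equivariant. There is hence a unique
$$t=\sum_{[g]}t(g)\,[g]\,,\qquad t(g)\in\ql[C]\,,$$
summed over the conjugacy classes of $P$, with $\chi(t)=\log f(\chi)$ for all $\chi$. Set $\Phi(a[g])={\rm Fr}(a)[g^l]$ and $t'=t-\frac1l\Phi(t)$.

\begin{stmt}{Lemma d} All coefficients $t'(g)$ lie in $O$.
\end{stmt}

\proof Let $1\ne g\in P$, and take the test pair $U=C\times\langle g\rangle$, $V=C_{\bar G}(g)$. The family $a=(\ver_{V'}^Uf_{V'})$ is a unit of $\fE(U,V)$, hence of $\fW(U,V)=(\fB\otimes O)[\langle g\rangle]$. Some power of $a$, with exponent prime to $l$, has the form $1+z$ with $z$ in the radical. Lift $z$ to a polynomial $z(x)$ over $\fB\otimes O$. Differentiation shows that the coefficient of $x^i$ in $z(x)^j$ is divisible by $j$ whenever $l\nmid i$. So the coefficient of $g$ in $z^j/j$, and therefore in $\log a$, belongs to $\fB\otimes O$. The congruence at $V'=U$ now gives
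$$\sum_{U\le V'\le V}\mu(V'/U)\cdot\big(\text{coefficient of $g$ in }\ver_{V'}^U\log f_{V'}\big)\ \in\ [V:U]\,O\,.\leqno(4.1)$$

We evaluate the sum. By the formula for induced characters, the coefficient of $h$ in $\log f_{C\times\langle h\rangle}$ is $[C_P(h):\langle h\rangle]\,t(h)$ for every $h\in P$. The term $V'=U$ is thus $[V:U]\,t(g)$.

As $U$ is central, $\ver_{V'}^U$ raises group elements to the power $[V':U]$. If $g$ is such a power, then $V'/C$ is cyclic, because $g\ne1$. In that case $\mu(V'/U)$ is $-1$ for $[V':U]=l$ and $0$ for larger index. So the remaining terms add up to
$$-\sum_{h^l=g}[C_P(h):\langle h\rangle]\,{\rm Fr}\,t(h)=-\frac{[V:U]}{l}\sum_{[h]\,:\,[h^l]=[g]}{\rm Fr}\,t(h)\,,$$
since each such class $[h]$ contains $[C_P(g):C_P(h)]$ solutions of $h^l=g$. Hence the sum in (4.1) is $[V:U]\,t'(g)$, and $t'(g)\in O$.

The sum of all the $t'(g)$ lies in $(1-\frac1l{\rm Fr})\log O^\times\subseteq O$. So $t'(1)\in O$ as well. \qed

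We may now treat each factor of $O$ separately. By [Ol, Theorem 6.6], the image of the integral logarithm $(1-\frac1l\Phi)\log$ on $O[P]^\times$ is the kernel of the map $\sum a_g[g]\mapsto\prod g^{{\rm Tr}\,a_g}\in P^\ab$. This map factors through $O[P^\ab]$, where $t'$ becomes the integral logarithm of $f_{\bar G}$. So $t'$ is the integral logarithm of a unit $y$.

The eigenvalues of $\Phi$ are $0$ and roots of unity, so $1-\frac1l\Phi$ is injective. Hence $\eta=f/\Det y$ takes its values in the roots of unity, and every $\eta_V$ is a torsion unit. By Higman's theorem [Ol, Theorem 7.3], $\eta_V$ is a root of unity of $O$ times an element of $(V/C)^\ab$. Changing $y$ by a unit of this kind, we arrange that $\eta_{\bar G}=1$.

The families of $\Det y$ satisfy the congruences. To see this, lift $y$ to $\La G$ and use Lemma {\sc e} below, which depends only on (III), with $r=0$ and $T_0=0$. So for $[V:U]=l$ we have $\eta_U\equiv\ver_V^U\eta_V$ modulo traces. The coefficient of $1$ in a trace lies in $lO$, so $\eta_V=1$ forces $\eta_U=1$. Every $U\ge C$ is reached from $\bar G$ by steps of index $l$. Hence $\eta=1$. \qed

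\Section{5}{Proof of part 3 of the Theorem}

The formula for the pairing holds for every $A$, by construction. Also $\partial([A][\ga-1]^{-1})=\mho$. It therefore suffices to show that
$$f=L_{K/k}\cdot\Det(\ga-1)/\Det A$$
equals $\Det y$ for a unit $y$ of $\La G$, since we may then multiply the first row of $A$ by $y$. Both $\mho$ and $L_{K/k}$ are compatible with restriction and deflation ([RW2, Proposition 12] and [RW10, Appendix]). So by (II) we may assume that $G$ is $l$-elementary. By the same compatibility and (I), for every open $V\le G$ the element
$$f_V=\lambda_V\,(\ga-1)_V/A_V$$
is a unit of $\La V^\ab$. In particular, the values of $f$ are units of $\La^{\rm c}\Ga_k$. Composing with the augmentation gives, on each finite quotient $\bar G=C\times P$, a homomorphism $\bar f$ with units $\bar f_V$ as in Proposition 4. We will verify the congruences for $\bar f$.

Fix a test pair $(U,V)$, and abbreviate its two rings by $\fE\supseteq\fW$. Let $G'=G\times\Sigma$ and $A'$ be as in Proposition 1, with $\Sigma=(\Z/l^n)^r$. Put $R=\zl[[\Ga_k\times\Sigma]]$ and $R_\wedge=\La_\wedge(\Ga_k\times\Sigma)$. For $U\le V'\le V$, let $V'_\sharp$ be the preimage of $V'$ in $G'$.

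To a system of elements $z_{V'_\sharp}\in\La_\wedge (V'_\sharp)^\ab$ we attach a family as follows: transfer to $U_\sharp^\ab$, then push forward along $U_\sharp^\ab\to U^\ab\times\Ga_k\times\Sigma$. The systems coming from square matrices over $\La G'$, or from the pseudomeasures of $(K'/k,S')$, are compatible with conjugation. Their families thus lie in $\fE\otimes R_\wedge$, and in $\fE\otimes R$ when the system is integral.

\begin{stmt}{Lemma e} The family of any square matrix $x$ over $\La G'$ lies in $\fW\otimes R$. So does the family of the elements $\lambda_{V'_\sharp}(\ga-1)_{V'_\sharp}$.
\end{stmt}

\proof By flatness, $\fW\otimes R_\wedge$ is cut out of $\fE\otimes R_\wedge$ by the defining congruences. For the congruence at $V'$, apply (III) to the group $N_V(V')_\sharp/[V'_\sharp,V'_\sharp]$ and its abelian normal subgroup $(V'_\sharp)^\ab$. Then transfer and push forward, which takes traces to traces. This shows that the families of the pseudomeasures and of invertible matrices over $\La_\wedge G'$ lie in the ring $\fW\otimes R_\wedge$.

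As $\fE/\fW$ is finite, $(\fE/\fW)\otimes R$ embeds in $(\fE/\fW)\otimes R_\wedge$. The second assertion follows, because $\ga-1$ is invertible in $\La_\wedge G'$ and the products are integral.

For the first, note that the characteristic polynomial of $x$ over $\La\Ga$ has only finitely many roots in $\La_\wedge\Ga/l$. So $x+(\ga-1)^i$ is invertible over $\La_\wedge G'$ for almost all $i$, and its family lies in $\fW\otimes R$. Now let $i\to\infty$. \qed

Form $f'$ from $(K'/k,S',A')$ as $f$ was formed from $(K/k,S,A)$. The deflation of $A'$ to $G$ is block triangular, with diagonal blocks $A$ and $1-\ph_i/q_i$. By (2.1), $f'$ therefore deflates to $f$. Let $\mathbf a\in\fW\otimes R$ and $\mathbf f\in\fE\otimes R$ be the families of $A'$ and $f'$. Setting all $T_i=0$ in $\mathbf f$ gives the family of $\bar f$, and Lemma {\sc e} says that
$$\mathbf a\cdot\mathbf f=0\quad\text{in}\quad(\fE/\fW)\otimes R\,.\leqno(5.1)$$
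It remains to cancel $\mathbf a$.

Fix a character $\beta:C\to\Fl^\times$, also viewed as a character of $G$, and let $e_\beta\in\zl[C]\subseteq\fW$ be the corresponding primitive idempotent. Let $N=e_\beta(\fE/\fW)$, and let $e$ be its length as a $\fW$-module. Take $r$ and $c$ from Proposition 3. Put $c_1=c\,|\bar G|$ and $\fn=(T_0,\dots,T_r)$. Choose $n$ so large that $l^n>c_1$ and that $N[[T_0,\dots,T_r]]/\fn^{ec_1+1}$ is a quotient of $N\otimes R$. Then choose $G'$ and $A'$ as in Proposition 3.

The ring $\prod_{V'}\zl[U^\ab]$ is finite over $\fW$. So every simple subquotient of $N$ is $\fW/\mathfrak m$, where $\mathfrak m$ is the kernel of $a\mapsto\beta(a_{V'})$ for some $V'$. We compute $\mathbf a$ modulo $\mathfrak m$. With $j=[V':U]$, we have $\theta\circ\ver=\theta^j$ on $V'_\sharp$. So $\mathbf a$ becomes the determinant of $A'$ on $\theta^j\otimes\mathbb F_l[G'/V'_\sharp]$. This module has a filtration with $[\bar G:V']$ factors $\theta^j$, because $G'$ acts on the cosets through an $l$-group. Since $j$ is a power of $l$, $\det\theta^j(A')=(\det\theta(A'))^j$. Hence
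$$\mathbf a\bmod\mathfrak m=(\det\theta(A'))^{[\bar G:U]}\,,$$
and this contains a monomial of degree $\le c_1$.

Let $N=N_0\supset\dots\supset N_e=0$ be a composition series. Suppose that, modulo $\fn^{(e-i)c_1+1}$, the image of $e_\beta\mathbf f$ has its coefficients in $N_i$. This is true for $i=0$. Orders of power series over the field $\fW/\mathfrak m$ add under multiplication. So (5.1), read in $N_i/N_{i+1}$, shows that the coefficients lie in $N_{i+1}$ modulo $\fn^{(e-i-1)c_1+1}$. After $e$ steps we find that the constant term of $e_\beta\mathbf f$ vanishes in $N$. As $\beta$ was arbitrary, the family of $\bar f$ lies in $\fW$.

By Proposition 4, for each $\bar G$ the units of $\zl[\bar G]$ with determinant $\bar f$ form a non-empty compact set. These sets form an inverse system, and we let $y\in(\La G)^\times$ lie in its limit. Then $f(\chi)$ and $(\Det y)(\chi)$ have the same augmentation for all $\chi\in R_lG$. Twisting $\chi$ by the characters of finite order of $\Ga_k$ shows that they agree at all those characters. Hence $f=\Det y$, and the {\sc Theorem} is proved. \qed

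\bigskip\bigskip
{\sc References}

\small
\begin{tabular}{rp{13cm}}
{[An]} & Angurel, A., {\em Ultra Kolyvagin systems and higher Fitting ideals of Iwasawa Selmer groups.} arXiv:2605.26917\\
{[BBDS]} & Bullach, D., Burns, D., Daoud, A. and Seo, S., {\em Dirichlet $L$-series at $s=0$ and the scarcity of Euler systems.} arXiv:2111.14689\\
{[DK]} & Dasgupta, S. and Kakde, M., {\em On the Brumer--Stark conjecture.} Ann. of Math. {\bf 197} (2023), 289--388\\
{[DR]} & Deligne, P. and Ribet, K., {\em Values of abelian $L$-functions at negative integers over totally real fields.} Invent. Math. {\bf 59} (1980), 227--286\\
{[Gr]} & Gross, B., {\em On the values of abelian $L$-functions at $s=0$.} J. Fac. Sci. Univ. Tokyo {\bf 35} (1988), 177--197\\
{[JN]} & Johnston, H. and Nickel, A., {\em An unconditional proof of the abelian equivariant Iwasawa main conjecture and applications.} arXiv:2010.03186 (version of December 2024)\\
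{[Ka]} & Kakde, M., {\em The main conjecture of Iwasawa theory for totally real fields.} Invent. Math. {\bf 193} (2013), 539--626\\
{[Km]} & Kumar, A., {\em Horizontal Iwasawa theory and applications.} arXiv:2612.08228\\
{[KN]} & Kriz, D. and Nordentoft, A., {\em Horizontal $p$-adic $L$-functions.} arXiv:2310.20678\\
{[KT]} & Kratzer, C. and Th\'evenaz, J., {\em Fonction de M\"obius d'un groupe fini et anneau de Burnside.} Comment. Math. Helv. {\bf 59} (1984), 425--438\\
{[Ku]} & Kurihara, M., {\em Refined Iwasawa theory and Kolyvagin systems of Gauss sum type.} Proc. London Math. Soc. {\bf 104} (2012), 728--769\\
\end{tabular}

\begin{tabular}{rp{13cm}}
{[Mi]} & Milne, J.S., {\em Arithmetic Duality Theorems.} Second edition (2006)\\
{[NSW]} & Neukirch, J., Schmidt, A. and Wingberg, K., {\em Cohomology of Number Fields.} Second edition, Springer (2008)\\
{[Ol]} & Oliver, R., {\em Whitehead Groups of Finite Groups.} LMS Lecture Notes {\bf 132} (1988)\\
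{[Ru]} & Rubin, K., {\em Kolyvagin's system of Gauss sums.} Progr. Math. {\bf 89} (1991), 309--324\\
{[RW]} & Ritter, J. and Weiss, A.,\newline
2. {\em Towards equivariant Iwasawa theory, II.} Indag. Math. {\bf 15} (2004), 549--572\newline
10. {\em On the `main conjecture' of equivariant Iwasawa theory.} J. Amer. Math. Soc. {\bf 24} (2011), 1015--1050 (numbering as in the version of April 2010, arXiv:1004.2578)\newline
u. {\em On uniqueness in equivariant Iwasawa theory.} arXiv:2608.22601\\
{[Sa]} & Sakamoto, R., {\em A higher rank Euler system for the multiplicative group over a totally real field.} arXiv:2002.04871\\
{[Se]} & Serre, J.-P., {\em Sur le r\'esidu de la fonction z\^eta $p$-adique d'un corps de nombres.} C. R. Acad. Sci. Paris {\bf 287} (1978), 183--188\\
{[Tu]} & Turaev, V., {\em Torsions of 3-dimensional Manifolds.} Progr. Math. {\bf 208} (2002)
\end{tabular}

\end{document}
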